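\documentclass[twoside,centertags]{amsart}

\usepackage[all]{xy}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{addendum}[theorem]{Addendum}

\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathscr{C}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\G}{\mathscr{G}}
\newcommand{\K}{\mathscr{K}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\N}{\mathscr{N}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\Q}{\mathscr{Q}}
\newcommand{\Sh}{\mathscr{S}}
\newcommand{\T}{\mathscr{T}}
\newcommand{\Db}{\mathrm{D^b}}
\newcommand{\Hb}{\overline{H}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Fp}{\mathbb{F}_p}
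\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{D\'evissage along a homology theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a d\'evissage theorem for stable $\infty$-categories which need not carry a $t$-structure. The hypotheses concern a homology theory $H\colon \C \to \A$ with values in a noetherian abelian category of finite global dimension. We show that the homotopy $K$-theory of $\C$ is determined by the Quillen $K$-theory of $\A$, and that the fiber of $K(\C) \to KH(\C)$ is a relative topological cyclic homology. Thus a functor which satisfies Quillen's d\'evissage condition on homology is a $KH$-equivalence, and its failure to be a $K$-equivalence is measured exactly by $TC$. It follows that Rognes' localization sequence, which is not exact in $K$-theory, is exact in $KH$ at all heights and primes. It also follows that the $n$-th monochromatic layer has the same homotopy K-theory as Morava $K$-theory $K(n)$ when $p-1$ does not divide $n$.
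\end{abstract}

\maketitle

\section{Introduction}

Quillen's d\'evissage theorem \cite{Qu} identifies the $K$-theory of an abelian category with that of a subcategory through which every object can be filtered. Waldhausen \cite[p.~188]{Wa} and Thomason--Trobaugh \cite[1.11.1]{TT} asked for a theorem of this kind for Waldhausen categories. Raptis \cite{Ra} proved one under an \emph{admissibility} assumption. He also showed that, in the presence of his d\'evissage condition, this assumption is equivalent to the conclusion. The problem is therefore to understand the obstruction to admissibility.

The obstruction vanishes when there is a suitable bounded $t$-structure. This follows from Barwick's theorem of the heart \cite{Bar} and its extensions by Antieau--Gepner--Heller \cite{AGH}, Burklund--Levy \cite{BL} and, for Weibel's homotopy $K$-theory $KH$, Efimov \cite{Ef}. See also \cite{Wei} for an abstract criterion. But two of the main examples behind the problem lie outside the scope of these theorems. The first is Rognes' question whether
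\begin{equation}\label{rognes}
K(BP\langle n-1\rangle) \longrightarrow K(BP\langle n\rangle) \longrightarrow K(E(n))
\end{equation}
is a fiber sequence. This holds for $n=0$ by Quillen and for $n=1$ by Blumberg--Mandell \cite{BM}, and it fails for $n \geq 2$ by Antieau--Barthel--Gepner \cite{ABG}. The second is the $n$-th layer of Waldhausen's chromatic tower \cite{Wa}. This is the $K$-theory of the category $\M_n$ of compact $K(n)$-local spectra, which one would like to reduce to the $K$-theory of the ``residue field'' $K(n)$.

In both examples Quillen's d\'evissage condition is satisfied after passing to \emph{homology}. The purpose of this paper is to determine exactly what this implies. We consider homology theories $H \colon \C \to \A$, where $\C$ is a stable $\infty$-category and $\A$ is a noetherian abelian category with a shift $[1]$. We call $H$ \emph{regular of dimension $\leq d$} if $\A$ has global dimension $\leq d$, the objects and morphisms of $\A$ can be realized in $\C$ up to epimorphisms, and the ideal of morphisms killed by $H$ is nilpotent (Definition \ref{regular-def}). Such a theory determines an exact structure on $\C$, with a derived category $\D_H$, and we set
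$$TC(H) := \fib\big(TC(\D_H) \to TC(\Db(\A))\big).$$

\begin{theoremA}[see Theorem \ref{main}]
Let $H \colon \C \to \A$ be a regular homology theory of dimension $\leq d$. Then there are fiber sequences
$$K(\A) \xrightarrow{\ 1+[1]\ } K(\A) \longrightarrow KH(\C) \quad \text{and} \quad TC(H) \longrightarrow K(\C) \longrightarrow KH(\C),$$
and $TC(H)$ is $(2-d)$-connective.
\end{theoremA}

\begin{theoremA}[D\'evissage, see Theorem \ref{devissage}]
Let $\C' \to \C$ be an exact functor which is compatible with regular homology theories $H' \colon \C' \to \A'$ and $H \colon \C \to \A$. Suppose that $\A' \subset \A$ satisfies the assumptions of Quillen's d\'evissage theorem. Then $KH(\C') \to KH(\C)$ is an equivalence, and
$$\fib\big(K(\C') \to K(\C)\big) \simeq \fib\big(TC(H') \to TC(H)\big).$$
\end{theoremA}

These theorems apply to both examples. The sequence \eqref{rognes} becomes a fiber sequence when $K$ is replaced by $KH$, for all $n$ and $p$, and its defect in $K$-theory is a $TC$-term (Theorem \ref{ring-devissage}). For the chromatic layers we obtain the following integral statement.

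\begin{theoremA}[see Theorem \ref{chromatic}]
Suppose that $p-1$ does not divide $n$. Then a zigzag of exact functors induces an equivalence
$$KH(\M_n) \simeq KH(K(n)) \simeq K(\Fp) \oplus \Sigma K(\Fp).$$
The fiber of $K(\M_n) \to KH(\M_n)$ is $TC(E(n)_*)$, and $K_j(\M_n) = 0$ for $j < 2-n^2-n$.
\end{theoremA}

The closest earlier results are the following. Barwick--Lawson \cite{BaL} proved d\'evissage at the closed point of a regular connective ring spectrum, where a $t$-structure is available. Levy \cite{Le} described $K(\M_1)$ in terms of $TC$. The same paper announces a computation, joint with Burklund, of the $K$-theory of all chromatic layers after inverting $p$. Levy--Sosnilo \cite{LS} extended trace methods to a class of nonconnective categories. They announce that Levy will use this to give integral formulas for certain $K(n)$-local categories, which may overlap with the $TC$ part of Theorem \ref{chromatic}. We do not treat the telescopic layers or the case $(p-1) \mid n$, and we do not compute the $TC$-terms. The assumption of finite dimension cannot be dropped from Theorem \ref{main} (Remark \ref{sharp}).

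\medskip

\noindent \textbf{Outline of the proofs.} The category $\D_H$ is the deformation of $\C$ studied by Pstr\k{a}gowski \cite{Ps} and Patchkoria--Pstr\k{a}gowski \cite{PP}. It comes with exact functors
\begin{equation}\label{span}
\C \xleftarrow{\ L\ } \D_H \xrightarrow{\ \Hb\ } \Db(\A).
\end{equation}
The functor $L$ is a localization, and its kernel has a bounded $t$-structure with heart $\A$. For the split exact structure, this $t$-structure is used in \cite{RSW}, following Neeman. Thus the left half of \eqref{span} is controlled by the theorem of the heart. We show that $\Hb$ behaves like a nilpotent extension of connective rings, so the right half is controlled by the Dundas--Goodwillie--McCarthy theorem. The invariance theorem needed here (Theorem \ref{invariance}) is a variant of the main theorem of \cite{LS}. We give a different proof, by descending induction on connectivity, which uses the lax pullbacks of Tamme \cite{Ta} and Land--Tamme \cite{LT}.

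\medskip

\noindent \textbf{Organization of the paper.} Section 2 collects the results on localizing invariants that we use. Section 3 proves the invariance theorem, and Section 4 studies the diagram \eqref{span}. Section 5 contains the main theorems and the two examples.

\section{Recollections}

\subsection{Stable categories} A \emph{stable category} will mean a small, idempotent complete, stable $\infty$-category, and $K$ denotes nonconnective $K$-theory. In positive degrees, the $K$-theory of a Waldhausen category with factorizations and the 2-out-of-3 property is the $K$-theory of an associated stable category, so this setting covers the one of \cite{Ra}.

An exact functor $F \colon \D \to \D'$ extends to the $\Ind$-completions, where it has a colimit preserving right adjoint $F^R$. We say that $F$ \emph{generates} if its image generates $\D'$ as a thick subcategory. Equivalently, $F^R$ is conservative. A sequence $\K \subset \D \to \D'$ is \emph{exact} if it identifies $\D'$ with the idempotent completion of $\D/\K$. A \emph{localizing invariant} is a functor to spectra which takes exact sequences to fiber sequences; it need not preserve filtered colimits. We will use the following standard criterion:
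\begin{itemize}
\item[($*$)] The sequence $\K \subset \D \xrightarrow{F} \D'$ is exact if $F$ generates, $F(\K)=0$, and the cofiber of $X \to F^RFX$ lies in $\Ind(\K)$ for all $X$ in a generating set of $\D$.
\end{itemize}
Indeed, $F^RFX$ is then the localization of $X$ away from $\K$.

For a small additive $\infty$-category $\PP$, we write $\Perf(\PP)$ for the compact objects in the category of additive functors $\PP^{\mathrm{op}} \to \mathrm{Sp}$.

\subsection{Truncating invariants}\label{truncating} A localizing invariant $E$ is \emph{truncating} if $E(R) \simeq E(\pi_0R)$ for every connective ring spectrum $R$. In this case $E(\Perf(\PP)) \simeq E(\Perf(h\PP))$ for every additive $\infty$-category $\PP$, where $h\PP$ is the homotopy category \cite{ES}. The Dundas--Goodwillie--McCarthy theorem says that the fiber of the cyclotomic trace $K \to TC$ is truncating \cite{DGM}.

We also need Waldhausen's estimate \cite{Wa}, \cite[Lemma 2.4]{LT}. If a map $f$ of connective ring spectra has $a$-connective fiber, $a \geq 1$, then $\fib K(f)$ is $(a+1)$-connective. By passing to filtered colimits, this extends to additive $\infty$-categories.

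\subsection{Homotopy $K$-theory} Let $\C[t] = \C \otimes \Perf(\mathbb{S}[\mathbb{N}])$. For a localizing invariant $E$, let $NE(\C)$ be the fiber of the map $E(\C[t]) \to E(\C)$ given by $t=0$. Let $E^{(1)}$ be the cofiber of the map $NE \to E$ given by $t=1$. Iterating this construction, we obtain the $\mathbb{A}^1$-localization of $K$-theory (cf.\ \cite{Ef}):
$$KH = \colim_m K^{(m)}.$$
It is localizing and satisfies $KH(\C) \simeq KH(\C[t])$. The next lemma is \cite[Proposition 3.14]{LT} in the $\mathbb{Z}$-linear case.

\begin{lemma}\label{KH-truncating}
$KH$ is truncating.
\end{lemma}
\begin{proof}
For $a \geq 1$, let $c(a) \leq \infty$ be the least connectivity of $\fib KH(f)$, where $f \colon R \to S$ ranges over the maps of connective ring spectra with $a$-connective fiber. The function $c$ is nondecreasing. Waldhausen's estimate, applied to all polynomial extensions of $f$, gives $c(a) \geq a+1$. So it suffices to show that $c(a) \geq c(a+1)$.

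Let $J = \fib(f)$, and let $R' = S \times_{S \otimes_R S} S$ be the universal square-zero extension of $S$ under $R$ \cite[7.3.5, 7.4.1]{Lu}. The map $R \to R'$ has the $2a$-connective fiber $J \otimes_R J$, and $I = \fib(R' \to S)$ is $a$-connective.

The ring $P = R' \times_S R'$ is the trivial square-zero extension $R' \oplus I$. Multiplying $I$ by $t$ defines a homotopy $P \to P[t]$, which shows that $KH(P) \simeq KH(R')$. By the main theorem of \cite{LT}, there is a ring $Q$ over $S$, with underlying spectrum $R' \otimes_P R'$, such that $KH(Q)$ is the pushout of $KH(R') \leftarrow KH(P) \to KH(R')$. Hence $KH(R') \simeq KH(Q)$. The fiber of $Q \to S$ is $\Sigma^2 (I \otimes_P I)$, which is $(2a+2)$-connective. Therefore $c(a) \geq \min\{c(2a), c(2a+2)\} \geq c(a+1)$.
\end{proof}

\subsection{D\'evissage and the theorem of the heart}

\begin{theorem}[Quillen \cite{Qu}]\label{quillen}
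Let $\A' \subset \A$ be a full exact abelian subcategory, closed under subobjects and quotients. If every object of $\A$ has a finite filtration with subquotients in $\A'$, then $K(\A') \simeq K(\A)$.
\end{theorem}

\begin{theorem}[Theorem of the heart]\label{heart}
Let $\T$ be a stable category with a bounded $t$-structure whose heart $\A$ is noetherian. Then the maps $K(\A) \to K(\T) \to KH(\T)$ are equivalences of connective spectra.
\end{theorem}

The first equivalence is \cite{Bar} together with \cite{AGH}. The second holds because $\T[t]$ again has a bounded $t$-structure with noetherian heart \cite{AGH}, and $K(\T) \simeq K(\T[t])$ \cite{BL}.

\section{Categories of Finite Width}

\subsection{Frames} Let $\G_0$ be a set of objects which generates a stable category $\D$ as a thick subcategory. It determines a $t$-structure on $\Ind(\D)$, compatible with filtered colimits, whose connective part is generated by $\G_0$ under colimits and extensions.

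\begin{definition}
We call $\G_0$ a \emph{frame of width $\leq d$} if every connective $Z \in \Ind(\D)$ has the following properties:
\begin{itemize}
\item[(F1)] $\map(G,Z)$ is $(-d)$-connective for all $G \in \G_0$,
\item[(F2)] there is a map $\bigoplus_i G_i \to Z$ with $G_i \in \G_0$ and $1$-connective cofiber.
\end{itemize}
Given a frame and $a \geq 1$, an exact functor $F \colon \D \to \D'$ is \emph{$a$-connective} if it generates and the functor $J_F = \fib(\id \to F^RF)$ takes connective objects to $a$-connective objects.
\end{definition}

It suffices to check the last condition on the objects of $\G_0$.

\begin{lemma}\label{transport}
Let $\G_0$ be a frame of width $\leq d$ and let $F \colon \D \to \D'$ be $1$-connective. Then $F(\G_0)$ is a frame of width $\leq d$. An object $Z \in \Ind(\D')$ is $a$-connective if and only if $F^RZ$ is.
\end{lemma}
\begin{proof}
The functor $F^R$ is left $t$-exact because $F$ is right $t$-exact. It is right $t$-exact because it preserves colimits and each $F^RFG$ is connective. Since $F^R$ is also conservative, it detects connectivity. Now (F1) follows by adjunction. For (F2), choose $\bigoplus G_i \to F^RZ$ surjective on $\pi_0$. This map factors through $F^R(\bigoplus FG_i)$, so its adjoint $\bigoplus FG_i \to Z$ is surjective on $\pi_0$.
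\end{proof}

\subsection{Highly connective functors}

\begin{proposition}\label{base}
Suppose that $\D$ has a frame of width $\leq d$ and that $F \colon \D \to \D'$ is $(d+1)$-connective. Then there is a functor $\PP \to \PP'$ of additive $\infty$-categories, inducing an equivalence $h\PP \simeq h\PP'$, such that
$$\fib\big(E(\D) \to E(\D')\big) \simeq \fib\big(E(\Perf(\PP)) \to E(\Perf(\PP'))\big)$$
for every localizing invariant $E$.
\end{proposition}
\begin{proof}
Let $\PP \subset \D$ be the full subcategory of those connective objects $G$ for which $\map(G,Z)$ is $(-d)$-connective whenever $Z$ is connective. It is additive and contains $\G_0$. Call a map $G' \to G$ in $\PP$ a \emph{cover} if its fiber is connective. The fiber then lies in $\PP$, and covers are closed under composition.

\emph{Step 1. Every map $f$ from $G \in \PP$ to a $1$-connective object vanishes on a cover.} Apply (F2) to $\fib(f)$. This gives a map $\bigoplus G_i \to G$ which is surjective on $\pi_0$ and is killed by $f$. Since $G$ is compact, its restriction to some finite subsum is still surjective on $\pi_0$.

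\emph{Step 2. The functor $\Phi \colon \Perf(\PP) \to \D$ is a localization.} Write $U = \Phi^R$, so that $U(Z) = \map(-,Z)|_{\PP}$. The representable $\PP$-modules are $y(G) = \tau_{\geq 0}U(G)$. For a cover $e \colon G' \to G$, the total cofiber of $y(\fib e) \to y(G') \to y(G)$ is the discrete module
$$N_e = \operatorname{coker}\big([-,G'] \to [-,G]\big).$$
So $N_e$ is compact and $\Phi(N_e) = 0$. Let $\K$ be the thick subcategory generated by all $N_e$.

Call a discrete module \emph{effaceable} if each of its elements vanishes on a cover. By Step 1, applied to maps into $\cofib(e)$, each $N_e$ is effaceable. Sums and submodules of effaceable modules are effaceable, and every effaceable module is a quotient of a sum of modules $N_e$. Hence every effaceable module has a resolution by such sums, and so it lies in $\Ind(\K)$.

The cofiber $\tau_{<0}U(G)$ of $y(G) \to U(G)$ has at most $d$ nonzero homotopy modules. These are effaceable by Step 1. By ($*$), the sequence $\K \to \Perf(\PP) \to \D$ is exact.

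\emph{Step 3. Comparison with $\D'$.} Let $\PP' \subset \D'$ be the full subcategory on the objects $FG$ for $G \in \PP$. Let $\iota \colon \Perf(\PP) \to \Perf(\PP')$ be the induced functor. For $G,G' \in \PP$, the fiber of $\map(G',G) \to \map(FG',FG)$ is $\map(G',J_FG)$, which is $1$-connective. Hence $h\PP \simeq h\PP'$, and $\tau_{<0}U(G) \simeq \tau_{<0}U(F^RFG)$. It follows that the square
$$
\xymatrix{
\id \ar[r] \ar[d] & U\Phi \ar[d] \\
\iota^R\iota \ar[r] & UF^RF\Phi
}
$$
of colimit preserving functors is cartesian on representable modules, and therefore on all modules. In particular the unit $N \to \iota^R\iota N$ is an equivalence for $N \in \Ind(\K)$. So $\iota$ is fully faithful on $\K$.

Let $W$ be the cofiber of the map from the representable $\PP'$-module on $FG$ to $\map(-,FG)|_{\PP'}$. Then $\iota^RW \simeq \tau_{<0}U(G)$ lies in $\Ind(\K)$. The counit $\iota\iota^RW \to W$ is an equivalence, since it becomes one after applying the conservative functor $\iota^R$. So $W \in \Ind(\iota\K)$. By ($*$), the sequence $\K \to \Perf(\PP') \to \D'$ is exact. The result follows by comparing the two exact sequences.
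\end{proof}

\subsection{The invariance theorem}

\begin{theorem}[cf.\ \cite{LS}]\label{invariance}
Suppose that $\D$ has a frame of width $\leq d$ and that $F \colon \D \to \D'$ is $1$-connective. Then $E(F)$ is an equivalence for every truncating invariant $E$, and $\fib K(F)$ is $(2-d)$-connective.
\end{theorem}
\begin{proof}
Fix $d$. We prove the following claim by descending induction on $a \in \{1,\dots,d+1\}$: if $F$ is an $a$-connective functor whose source has a frame of width $\leq d$, then $E(F)$ is an equivalence and $\fib K(F)$ is $(a+1-d)$-connective. The case $a=d+1$ follows from Proposition \ref{base} and Subsection \ref{truncating}.

Let $F$ be $a$-connective with $1 \leq a \leq d$. Write $T = F^RF$ and $J = J_F$, and let $\eta \colon \id \to T$ be the unit. Let $\LL$ be the stable category of triples $(X,Y,f)$, where $X,Y \in \D'$ and $f \colon X \to FF^RY$ is a map in $\Ind(\D')$. Let $p_1,p_2 \colon \LL \to \D'$ be the projections, and put $i(Y) = (0,Y,0)$. The functor $i$ is left adjoint to $p_2$, and there is an exact sequence \cite{Ta}
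\begin{equation}\label{seq1}
\D' \xrightarrow{\ i\ } \LL \xrightarrow{\ p_1\ } \D'.
\end{equation}
Define $F_1 \colon \D \to \LL$ by $F_1(G) = (FG,FG,F\eta_G)$, and let $\D_1 \subset \LL$ be the thick subcategory generated by its image. We obtain a second exact sequence
\begin{equation}\label{seq2}
\D_1 \longrightarrow \LL \xrightarrow{\ q\ } \Q.
\end{equation}
Put $j = qi \colon \D' \to \Q$. The functor $\LL \to \D'$ that takes the cofiber of $X \to FF^RY \to Y$ vanishes on $\D_1$. So it induces a functor $r \colon \Q \to \D'$, and $rj \simeq \id$. We give $\D'$ the frame $F(\G_0)$.

\emph{(i) The functor $F_1 \colon \D \to \D_1$ is $2a$-connective.} Mapping spectra in $\LL$ are given by the pullback
$$\map(F_1G',F_1G) \simeq \map(FG',FG) \times_{\map(FG',\,FF^RFG)} \map(FG',FG).$$
By adjunction, $F_1^RF_1 \simeq T \times_{TT} T$, where the two maps are $T\eta$ and $\eta T$. The fiber of $\id \to T \times_{TT} T$ is $J \circ J$, which proves (i). We give $\D_1$ the frame $F_1(\G_0)$.

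\emph{(ii) The functor $j$ is $a$-connective.} There is a cofiber sequence $i(FG) \to F_1G \to (FG,0,0)$ in $\LL$. Since $F$ generates, it follows that $j$ generates. Let $Y \in \D'$ be connective, and let $\Gamma \in \Ind(\D_1)$ be the fiber of $iY \to q^Rq\,iY$. Then $J_j(Y) \simeq p_2\Gamma$. For $G \in \D$ we have
\begin{align*}
\map(F_1G,\Gamma) \simeq \map(F_1G,iY) &\simeq \fib\big(\map(FG,Y) \to \map(FG,FF^RY)\big) \\
&\simeq \map(G,JF^RY).
\end{align*}
So $F_1^R\Gamma \simeq JF^RY$ is $a$-connective. By Lemma \ref{transport}, $\Gamma$ is $a$-connective in $\Ind(\D_1)$. The restriction of $p_2$ to $\Ind(\D_1)$ is right $t$-exact because $p_2F_1 = F$. This proves (ii). We give $\Q$ the frame $jF(\G_0)$.

\emph{(iii) The functor $r$ is $(a+1)$-connective.} Let $Y \in \D'$ be connective. Applying $j^R$ to the unit $jY \to r^Rr\,jY$ gives a retraction of the unit $Y \to j^RjY$. So $j^RJ_r(jY) \simeq \Sigma J_j(Y)$, which is $(a+1)$-connective by (ii). Now apply Lemma \ref{transport}.

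All these frames have width $\leq d$, and $2a \geq a+1$. So the inductive hypothesis applies to $F_1$ and to $r$. For any localizing invariant $E$, the sequences \eqref{seq1} and \eqref{seq2} give
$$\fib E(p_1|_{\D_1}) \simeq E(\D_1) \times_{E(\LL)} E(\D') \simeq \fib E(j) \simeq \Sigma^{-1}\fib E(r).$$
Since $F = p_1F_1$, we obtain a fiber sequence
$$\fib E(F_1) \longrightarrow \fib E(F) \longrightarrow \Sigma^{-1}\fib E(r).$$
Both assertions of the claim follow.
\end{proof}

\section{The Derived Category of a Homology Theory}

\subsection{Regular homology theories} Let $\C$ be a stable category and let $\A$ be a small abelian category with an autoequivalence $[1]$. A \emph{homology theory} is a homological functor $H \colon \C \to \A$ together with an isomorphism $H\Sigma \cong [1]H$. A morphism $f$ in $\C$ is a \emph{cover} if $H(f)$ is an epimorphism, and a \emph{ghost} if $H(f)=0$. A fiber sequence $X'' \to X' \to X$ is \emph{$H$-exact} if $X' \to X$ is a cover. Equivalently, the connecting map $X \to \Sigma X''$ is a ghost.

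\begin{definition}\label{regular-def}
The homology theory $H$ is \emph{regular of dimension $\leq d$} if $\A$ is noetherian and the following hold:
\begin{itemize}
\item[(R1)] Every object of $\A$ is a quotient of some $H(X)$. For every $\varphi \colon H(X) \to H(Y)$, there is a cover $e \colon X' \to X$ such that $\varphi \circ H(e)$ is induced by a map $X' \to Y$.
\item[(R2)] $\Ext^s_{\A} = 0$ for $s>d$.
\item[(R3)] There is an $N$ such that every composite of $N$ ghosts is zero.
\end{itemize}
\end{definition}

\noindent \textbf{Assumptions.} In the rest of this section, $H$ is regular of dimension $\leq d$.

\subsection{The category $\D_H$} Let $\Sh$ be the $\infty$-category of additive functors $\C^{\mathrm{op}} \to \mathrm{Sp}$ which take $H$-exact sequences to fiber sequences. Equivalently, these are the additive sheaves for the topology generated by the covers. We recall its basic properties from \cite[\S 2]{Ps}; see also \cite{PP}.

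Let $\nu X$ be the sheafification of $\tau_{\geq 0}\map(-,X)$. The functor $\nu \colon \C \to \Sh$ is fully faithful, and $\map(\nu X,Z) \simeq Z(X)$. The objects $\nu X$ are compact generators of $\Sh$. Moreover, $\nu$ is the universal additive functor to a presentable stable $\infty$-category that takes $H$-exact sequences to cofiber sequences.

The objects $\nu X$ generate a $t$-structure on $\Sh$. Its heart is the category of additive sheaves of abelian groups, and $\pi_jZ$ is the sheafification of $X \mapsto \pi_j(Z(X))$. In particular, a map from $\nu X$ to a $1$-connective object vanishes on a cover of $X$.

Let $\D_H \subset \Sh$ be the subcategory of compact objects. The universal property gives the functors \eqref{span}, with $L(\nu X) = X$ and $\Hb(\nu X) = H(X)$. It also gives an autoequivalence $\sigma$ of $\Sh$ with $\sigma\nu X = \nu\Sigma^{-1}X$. For $M \in \Db(\A)$, write $\underline{M} = \Hb^R(M)$, so that
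$$\underline{M}(X) = \map_{\Db(\A)}(H(X),M).$$
Note that $\sigma\underline{M} \simeq \underline{M[-1]}$.

\begin{lemma}\label{sheaves}
\begin{itemize}
\item[(a)] The functor $M \mapsto \underline{M}$ is an exact equivalence from $\A$ to the finitely presented objects in the heart of $\Sh$.
\item[(b)] There is a cofiber sequence $\Sigma\sigma \xrightarrow{\ \tau\ } \id \to \Hb^R\Hb$ of endofunctors of $\Sh$, and $L(\tau)$ is an equivalence.
\item[(c)] For $M \in \A$, the object $\underline{M}$ is compact and $L(\underline{M})=0$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) A class in $\Ext^s(H(X),M)$ with $s>0$ vanishes on some epimorphism $M' \to H(X)$. By (R1), there is a cover $e$ of $X$ such that $H(e)$ factors through $M'$. Hence $\underline{M}$ lies in the heart, and $M \mapsto \underline{M}$ is exact on $\A$.

The map of presheaves $[-,X] \to \Hom(H(-),H(X))$ is locally surjective by (R1). It is locally injective because a ghost vanishes on its fiber, which is a cover. So $\pi_0\nu X \cong \underline{H(X)}$, and $\Hom(\underline{H(X)},\underline{M}) \cong \Hom(H(X),M)$. Every object of $\A$ has a presentation by objects $H(X)$, so the functor is fully faithful. Its image consists of the cokernels of maps between the finitely presented generators $\pi_0\nu X$.

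(b) By the proof of (a), the unit $\nu X \to \Hb^R\Hb\nu X$ is the truncation $\tau_{\leq 0}$. Its fiber is $\tau_{\geq 1}\nu X \simeq \Sigma\nu\Sigma^{-1}X$, naturally in $X$. The functor $L$ takes $\Sigma\nu\Sigma^{-1}X \to \nu X$ to the canonical equivalence. Now use the universal property of $\Sh$.

(c) By (R1), $M$ is the cokernel of $H(f)$ for some $f \colon X \to Y$. The total cofiber of $\nu(\fib f) \to \nu X \to \nu Y$ is the sheafification of the discrete presheaf $\operatorname{coker}([-,X] \to [-,Y])$. This sheafification is $\underline{M}$.
\end{proof}

\subsection{The special fiber}

\begin{proposition}\label{frame}
The objects $\nu X$ form a frame of width $\leq d$ on $\D_H$, and $\Hb \colon \D_H \to \Db(\A)$ is $1$-connective.
\end{proposition}
\begin{proof}
Property (F2) holds because a sheaf is generated by its sections. For (F1), by compactness it suffices to show that every map $x \colon \nu X \to Z = \Sigma^s\nu Y$ with $s>d$ is zero.

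The obstruction to lifting $x$ along $\tau$ lies in $\Ext^s(H(X),H(Y))$, which vanishes by (R2). Repeating this argument, we can write $x = \tau^N x'$ with $x' \colon \nu X \to \Sigma^N\sigma^NZ$, where $N$ is as in (R3).

The target of $x'$ is $N$-connective. So $x'$ vanishes on a cover of $X$, and it factors through the boundary map $\nu X \to \Sigma\nu X_1$ of an $H$-exact sequence. After $N$ such steps, $x'$ factors through a composite of $N$ boundary maps
$$\partial \colon \nu X \longrightarrow \Sigma^N\nu X_N = \Sigma^N\sigma^N\nu(\Sigma^NX_N).$$
Since $\sigma$ is an equivalence, $x' = \Sigma^N\sigma^N(g) \circ \partial$ for some $g \colon \nu(\Sigma^NX_N) \to Z$. By the naturality of $\tau$, we get $x = g \circ \tau^N \circ \partial$.

The map $\tau^N\partial \colon \nu X \to \nu(\Sigma^NX_N)$ has the form $\nu(h)$, because $\nu$ is fully faithful. Applying $L$ shows that $h$ is, up to sign, the composite of $N$ connecting maps. These are ghosts, so $h=0$ and $x=0$.

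Every $M \in \A$ has a resolution by objects $H(X)$. By (R2), $M$ is a retract in $\Db(\A)$ of a finite part of this resolution. So $\Hb$ generates. It is $1$-connective by Lemma \ref{sheaves}(b).
\end{proof}

\subsection{The generic fiber} Let $\T_H \subset \D_H$ be the thick subcategory generated by the objects $\underline{M}$ for $M \in \A$.

\begin{proposition}\label{generic}
The sequence $\T_H \to \D_H \xrightarrow{L} \C$ is exact, and $\T_H$ has a bounded $t$-structure with heart $\A$. Under the identifications of Theorem \ref{heart}, the functor $\Hb \colon \T_H \to \Db(\A)$ induces the map $1+[-1]$ on $K(\A)$.
\end{proposition}
\begin{proof}
The sheaf $L^RL\nu X = \map(-,X)$ is the colimit of the sheafifications of the presheaves $\tau_{\geq -k}\map(-,X)$. The successive cofibers in this sequence are shifts of the objects $\underline{H(\Sigma^kX)}$. So the sequence is exact by ($*$) and Lemma \ref{sheaves}(c).

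By Lemma \ref{sheaves}(a), the objects $\underline{M}$ form an abelian subcategory of the heart of $\Sh$ which is closed under extensions. Hence $\T_H$ consists of the bounded objects whose homotopy sheaves are of this form. This gives the $t$-structure.

For $M \in \A$, let $M' \in \Db(\A)$ be the fiber of the counit $\Hb(\underline{M}) \to M$. By a triangle identity, $\underline{M'}$ is the cofiber of the unit $\underline{M} \to \Hb^R\Hb(\underline{M})$. By Lemma \ref{sheaves}(b), this cofiber is $\Sigma^2\underline{M[-1]}$. The functor $\Hb^R$ is conservative and $t$-exact on $\Db(\A)$, and it is fully faithful on $\A$. So there is a cofiber sequence
$$\Sigma^2M[-1] \longrightarrow \Hb(\underline{M}) \longrightarrow M$$
which is natural in $M \in \A$. The last claim follows from additivity.
\end{proof}

\section{D\'evissage}

\subsection{The main theorems} Recall that $TC(H) = \fib TC(\Hb)$.

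\begin{theorem}\label{main}
Let $H \colon \C \to \A$ be a regular homology theory of dimension $\leq d$. Then there are fiber sequences
$$K(\A) \xrightarrow{\ 1+[1]\ } K(\A) \longrightarrow KH(\C) \quad \text{and} \quad TC(H) \longrightarrow K(\C) \longrightarrow KH(\C),$$
and $TC(H)$ is $(2-d)$-connective.
\end{theorem}
\begin{proof}
Consider the following diagram, whose two lower rows are fiber sequences by Proposition \ref{generic}:
$$
\xymatrix{
& K(\Db(\A)) & \\
K(\T_H) \ar[r] \ar[d]_{\simeq} \ar[ru] & K(\D_H) \ar[r] \ar[d] \ar[u]_{K(\Hb)} & K(\C) \ar[d] \\
KH(\T_H) \ar[r] & KH(\D_H) \ar[r] & KH(\C).
}
$$
The left vertical map is an equivalence by Theorem \ref{heart}. So the fiber of $K(\C) \to KH(\C)$ agrees with the fiber of $K(\D_H) \to KH(\D_H)$.

By Proposition \ref{frame} and Theorem \ref{invariance}, the functor $\Hb$ induces an equivalence on every truncating invariant. Applying this to $KH$ (Lemma \ref{KH-truncating}) and using Theorem \ref{heart}, we get
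$$KH(\D_H) \simeq KH(\Db(\A)) \simeq K(\Db(\A)).$$
This identifies the map $K(\D_H) \to KH(\D_H)$ with $K(\Hb)$. Applying the same invariance to the fiber of the cyclotomic trace gives $\fib K(\Hb) \simeq TC(H)$. This spectrum is $(2-d)$-connective by Theorem \ref{invariance}. We have proved the second fiber sequence, as well as the equivalence
\begin{equation}\label{formula}
KH(\C) \simeq \cofib\big(K(\T_H) \to K(\Db(\A))\big).
\end{equation}
By Proposition \ref{generic}, the right side is the cofiber of $1+[-1]$. This map differs from $1+[1]$ by an automorphism of $K(\A)$.
\end{proof}

A \emph{morphism} of homology theories $(\C',H',\A') \to (\C,H,\A)$ consists of exact functors $\Phi \colon \C' \to \C$ and $\phi \colon \A' \to \A$, and an isomorphism $H\Phi \cong \phi H'$, all compatible with the shifts. Then $\Phi$ preserves the exact structures, so it induces a map of diagrams \eqref{span}. The description of $\underline{M}$ in the proof of Lemma \ref{sheaves}(c) shows that the induced functor $\T_{H'} \to \T_H$ restricts to $\phi$ on the hearts. The equivalence \eqref{formula} and the second fiber sequence of Theorem \ref{main} are natural with respect to such morphisms.

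\begin{theorem}[D\'evissage]\label{devissage}
Let $(\Phi,\phi) \colon (\C',H',\A') \to (\C,H,\A)$ be a morphism of regular homology theories. Suppose that $K(\phi)$ is an equivalence, for example because $\phi$ is an inclusion as in Theorem \ref{quillen}. Then $KH(\Phi)$ is an equivalence, and the following square is cartesian:
$$
\xymatrix{
TC(H') \ar[r] \ar[d] & K(\C') \ar[d] \\
TC(H) \ar[r] & K(\C).
}
$$
\end{theorem}
\begin{proof}
By Theorem \ref{heart}, both $\T_{H'} \to \T_H$ and $\Db(\A') \to \Db(\A)$ induce equivalences in $K$-theory. So $KH(\Phi)$ is an equivalence by \eqref{formula}. By Theorem \ref{main}, it is also the map between the horizontal cofibers of the square.
\end{proof}

\begin{addendum}\label{localization}
Consider morphisms of regular homology theories $H' \to H \to H''$ whose composite is zero. Suppose that $K(\A') \to K(\A) \to K(\A'')$ is a fiber sequence. The same proof shows that $KH(\C') \to KH(\C) \to KH(\C'')$ is a fiber sequence. It also shows that the sequences
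$$K(\C') \to K(\C) \to K(\C'') \quad \text{and} \quad TC(H') \to TC(H) \to TC(H'')$$
have equivalent total fibers.
\end{addendum}

\subsection{Example: Ring spectra}\label{rings} Call an $\mathbb{E}_1$-ring $R$ \emph{regular} if the graded ring $\pi_*R$ is left noetherian of finite global dimension $d$. Let $\A_R$ be the category of finitely generated graded $\pi_*R$-modules.

Then $H_R = \pi_* \colon \Perf(R) \to \A_R$ is a regular homology theory. Property (R1) holds because every perfect module is covered by a finite free module. For (R3), a ghost out of $X$ factors through the cofiber of such a cover. If $\pi_*X$ is projective then the ghost is zero, and otherwise the homotopy of this cofiber has smaller projective dimension. By induction, a composite of $d+1$ ghosts is zero.

Let $\PP_R$ be the additive $\infty$-category of finite sums of shifts of $R$. Covers of objects of $\PP_R$ split, and every perfect module has a finite resolution by retracts of such objects. So the objects $\nu\Sigma^jR$ form a frame of width $0$, and $\Hb_R$ is the functor $\Perf(\PP_R) \to \Perf(h\PP_R)$. Thus $TC(H_R)$ is an ordinary relative $TC$ of a connective ring with many objects, and it is $2$-connective.

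In particular, for every regular ring spectrum $R$, connective or not, we have $K_j(R) = 0$ for $j<0$ and $K_j(R) \cong KH_j(R)$ for $j \leq 1$.

\begin{theorem}\label{ring-devissage}
Let $R \to A$ be a map of regular $\mathbb{E}_1$-rings which identifies $\pi_*A$ with $\pi_*R/x$, where $x$ is a homogeneous central element. Then the transfer and the localization map form a fiber sequence
$$KH(A) \longrightarrow KH(R) \longrightarrow KH(R[x^{-1}]).$$
The total fiber of the corresponding sequence in $K$-theory is the total fiber of
$$TC(H_A) \longrightarrow TC(H_R) \longrightarrow TC(H_{R[x^{-1}]}).$$
This applies to $BP\langle n\rangle \to BP\langle n-1\rangle$ and $x=v_n$, for all $n$ and $p$.
\end{theorem}
\begin{proof}
The ring $R[x^{-1}]$ is regular, and $A$ is a perfect $R$-module. Restriction of scalars and localization are morphisms of homology theories, and their composite is zero. The sequence $K(\A_A) \to K(\A_R) \to K(\A_{R[x^{-1}]})$ is a fiber sequence by Quillen's localization theorem \cite{Qu} and Theorem \ref{quillen}. Now apply Addendum \ref{localization}.
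\end{proof}

Here any $\mathbb{E}_1$-structures for which $BP\langle n\rangle \to BP\langle n-1\rangle$ is a ring map may be used. Such structures are obtained by tensoring the $MU$-algebras $MU/x_i$ of \cite{An}. In the same way one obtains a ring map $E(n) \to K(n)$, which we fix from now on.

\subsection{Example: The monochromatic layers} Let $n \geq 1$, and let $E=E(n)$ be the Johnson--Wilson spectrum. Put $I_k = (p,v_1,\dots,v_{k-1}) \subset E_*$ and $K_* = E_*/I_n$. We regard $\M_n$ as the thick subcategory of $E$-local spectra generated by $L_nV$, where $V$ is a finite spectrum of type $n$. It is the kernel of $\Perf(L_n\mathbb{S}) \to \Perf(L_{n-1}\mathbb{S})$; see \cite{HS1}. Let $\N_n \subset \Perf(E)$ consist of the modules $W$ with $L_{n-1}^fW=0$. Base change and restriction of scalars give functors
\begin{equation}\label{zigzag}
\M_n \longrightarrow \N_n \longleftarrow \Perf(K(n)).
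\end{equation}
Let $\A_n$ be the category of finitely generated $I_n$-power torsion $E_*E$-comodules, and let $\A_n'$ be the corresponding category of graded $E_*$-modules. We will use the following known facts.
\begin{itemize}
\item[(C1)] There are finite spectra $\mathbb{S} \to V_i$ of type $n$ with $E_*V_i = E_*/J_i$, where the ideals $J_i$ are cofinal with the powers of $I_n$. If $L_{n-1}^fW=0$, then $W \simeq \colim_i DV_i \otimes W$ \cite[Propositions 4.22, 7.10]{HS1}. So a map $P \to W$ from a finite spectrum, or from a perfect $E$-module if $W$ is an $E$-module, factors through some $P \otimes V_i$.
\item[(C2)] Call a finite spectrum $P$ \emph{projective} if $E_*P$ is a projective $E_*$-module. Every finitely generated comodule is a quotient of such an $E_*P$. Every comodule map $E_*P \to E_*Y$ is induced by a map of spectra after precomposition with some $E_*$-surjection $P' \to P$ with $P'$ projective \cite[\S 3]{Ps}.
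\item[(C3)] Every object of $\A_n$ has a finite filtration whose subquotients are shifts of $K_*$ \cite{HS2}.
\item[(C4)] If $(p-1) \nmid n$, then $\Ext^{s,*}_{E_*E}(E_*,K_*) = 0$ for $s>n^2$. This is Morava's vanishing theorem \cite[6.2.10]{Rav}, combined with change of rings.
\item[(C5)] Let $\overline{E}$ be the fiber of $\mathbb{S} \to E$. The map $\overline{E}^{\otimes m} \to \mathbb{S}$ is $E$-locally zero for some $m$. This is the theorem of Hopkins and Ravenel; see \cite[\S 4]{Ma}.
\end{itemize}

\begin{proposition}\label{chromatic-regular}
The homology theory $\pi_* \colon \N_n \to \A_n'$ is regular. If $(p-1) \nmid n$, then $E_* \colon \M_n \to \A_n$ is regular of dimension $\leq n^2+n$.
\end{proposition}
\begin{proof}
We begin with $\M_n$. The category $\A_n$ has finite length by (C3).

(R1): An object of $\A_n$ is a quotient of $E_*P$ for some projective $P$. So it is a quotient of $E_*(P \otimes V_i) = E_*P/J_i$ for large $i$. Now let $\varphi \colon E_*X \to E_*Y$ be given, with $X,Y \in \M_n$. By (C2), there are a projective $P$ and a map $(e,g) \colon P \to X \oplus Y$ such that $E_*e$ is surjective and $E_*g = \varphi \circ E_*e$. By (C1), this map factors through $X' = L_n(P \otimes V_i) \in \M_n$. Since $E_*P \to E_*X'$ is surjective, $X' \to X$ is the required cover.

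(R2): The exact sequences of comodules
$$0 \to \Sigma^{|v_k|}E_*/I_k \xrightarrow{\ v_k\ } E_*/I_k \to E_*/I_{k+1} \to 0, \qquad 0 \leq k < n,$$
together with (C4), show that $\Ext^{s,*}_{E_*E}(K_*,K_*)=0$ for $s>n^2+n$. By (C3), the same bound holds for any two objects of $\A_n$.

It remains to check that these groups agree with the $\Ext$-groups in $\A_n$. For this it suffices to show that, given an inclusion of comodules $M' \subset M$ with $M' \in \A_n$, there is a map from $M$ to an object of $\A_n$ or a union of such objects which is injective on $M'$. Comodules are unions of their finitely generated subcomodules, which are noetherian, so the $\Ext$-groups may be computed among finitely generated comodules. For finitely generated $M$ we can take $M \to M/I_n^kM$ with $k$ large, by the Artin--Rees lemma and the invariance of $I_n$.

(R3): By Subsection \ref{rings}, there is an $N$ such that every composite $g \colon X \to Y$ of $N$ ghosts has $E \otimes g = 0$. Such a map $g$ lifts to $\overline{E} \otimes Y$. By (C5), a composite of $m$ such maps is zero.

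The argument for $\N_n$ is the same, with finite free $E$-modules in place of the projective spectra. In this case (R2) and (R3) hold because $E_*$ has finite global dimension.
\end{proof}

\begin{theorem}\label{chromatic}
Suppose that $(p-1) \nmid n$. Then the functors \eqref{zigzag} induce equivalences on $KH$, and
$$KH(\M_n) \simeq KH(K(n)) \simeq K(\Fp) \oplus \Sigma K(\Fp).$$
There is a fiber sequence
$$TC(E_*) \longrightarrow K(\M_n) \longrightarrow K(\Fp) \oplus \Sigma K(\Fp),$$
where $TC(E_*)$ is the spectrum associated with the homology theory $E_* \colon \M_n \to \A_n$. Moreover, $K_j(\M_n)=0$ for $j<2-n^2-n$.
\end{theorem}
\begin{proof}
By Proposition \ref{chromatic-regular}, the functors \eqref{zigzag} are morphisms of regular homology theories. They lie over the forgetful functors $\A_n \to \A_n' \leftarrow \A_{K(n)}$.

Put $w = 2(p^n-1)$. These three abelian categories have finite length. In each of them, the simple objects are the shifts $\Sigma^jK_*$ for $j \in \mathbb{Z}/w$, and they have endomorphism ring $\Fp$. By Theorem \ref{quillen}, the forgetful functors induce equivalences
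$$K(\A_n) \simeq K(\A_n') \simeq K(\A_{K(n)}) \simeq \bigoplus_{\mathbb{Z}/w} K(\Fp).$$
So the first claim follows from Theorem \ref{devissage}.

The shift permutes the $w$ summands cyclically, and $[w]$ acts as the identity on each of them. Since $w$ is even, the cofiber of $1+[1]$ is the cofiber of the zero map on $K(\Fp)$. The remaining claims follow from Theorem \ref{main} with $d=n^2+n$.
\end{proof}

\begin{remark}\label{sharp}
Neither the $TC$-term nor the assumption (R2) can be omitted. For the $TC$-term, this follows from Theorem \ref{ring-devissage} and \cite{ABG}.

For (R2), let $p$ be odd, let $\C = \Db(\Fp[C_p])/\Perf(\Fp[C_p])$, and let $H$ be Tate cohomology. The category $\C$ is generated by the trivial module, so (R1) holds as in Subsection \ref{rings}. There are only finitely many indecomposable objects, their morphism groups are finite, and ghosts lie in the radical. So (R3) holds as well. Both $\Perf(\Fp[C_p])$ and $\Db(\Fp[C_p])$ have homotopy $K$-theory $K(\Fp)$, and the map between them is multiplication by $p$. Hence $KH_0(\C) = \mathbb{Z}/p$. On the other hand, $\A$ has two simple objects, which are exchanged by the shift. So the cofiber of $1+[1]$ has $\pi_0 = \mathbb{Z}$.
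\end{remark}

\end{document}
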